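\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\Hb{\mathbb{H}}
\def\R{\mathbb{R}}
\def\m{\mathbf{m}}
\def\cR{\mathcal{R}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cQ{\mathcal{Q}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\sS{\mathsf{S}}
\def\one{\mathbf{1}}
\def\veps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\vol{\operatorname{vol}}
\def\sym{\operatorname{sym}}
\def\la{\langle}
\def\ra{\rangle}

\title[Stability of the hyperbolic PMT without spin]{On the Stability of the Hyperbolic Positive Mass Theorem in All Dimensions without the Spin Assumption}
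\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An asymptotically hyperbolic $n$-manifold with scalar curvature at least $-n(n-1)$ has non-negative mass, and only hyperbolic space has mass zero. We prove that this rigidity is stable in every dimension $n\ge 3$, with no spin, symmetry or graph assumption and no uniform control of the geometry. If the mass is at most $\m$, then after removing a bounded set of boundary area at most $C(n)(\m/\veps^2)^{\frac{n-1}{n-2}}$, the rest of the manifold embeds in $\Hb^n$ with distortion at most $\veps$. The power of $\m$ is optimal. Pointed measured Gromov--Hausdorff convergence to $\Hb^n$ follows for arbitrary base points.
\end{abstract}

\maketitle

\section{Introduction}

Time-symmetric initial data for an isolated gravitating system are modeled on Euclidean space when the cosmological constant vanishes, and on hyperbolic space $\Hb^n$ when it is negative. In both cases the positive mass theorem says that the model is the only configuration of least mass. The stability problem asks in what sense a manifold of small mass must resemble the model.

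Small mass does not rule out deep wells, or large regions hidden behind small horizons. In the asymptotically flat case, Huisken and Ilmanen \cite{HI} therefore conjectured that stability holds after removing a set with small boundary area. Results for special classes were obtained by Lee and Sormani \cite{LS} and by Huang and Lee \cite{HL}, among others. The conjecture was proved by Dong and Song \cite{DS} in dimension three, and recently by Wang and Zhang \cite{WZ} in all dimensions.

The mass of an asymptotically hyperbolic manifold was defined by Wang \cite{Wang} and by Chru\'sciel and Herzlich \cite{CH}, who proved its positivity for spin manifolds. The spin assumption was removed in stages \cite{ACG,CD,HJM}, and in all dimensions by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ}, building on Brendle and Wang \cite{BW}. Stability has been established under additional structure. Dahl, Gicquaud and Sakovich \cite{DGS} treated the end of a manifold that is conformally hyperbolic outside a fixed compact set. Sakovich and Sormani \cite{SS} assumed spherical symmetry, and Allen \cite{Allen} assumed a controlled smooth inverse mean curvature flow. Cabrera Pacheco \cite{CP} proved stability in the sense of currents for a class of graphs in $\Hb^{n+1}$, and with Graf and Perales \cite{CGP} obtained intrinsic flat stability for graphs.

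Here we answer the question behind \cite{CP} for general manifolds. The definitions are recalled in Section \ref{sec-mass}.

\begin{thm}\label{main}
For each $n\ge3$ there is a constant $C=C(n)$ with the following property. Let $(M^n,g)$ be asymptotically hyperbolic, with $R_g\ge -n(n-1)$ and mass at most $\m$, where $\m>0$. Suppose that $\partial M$ is empty, or minimal and outer-minimizing. Then for every $\veps\in(0,1)$ there are a closed connected domain $E\subset M\setminus\partial M$ with smooth boundary and a smooth embedding $\Phi:E\to\Hb^n$ such that $M\setminus E$ and $\Hb^n\setminus\Phi(E)$ are bounded and, with $b$ the hyperbolic metric,
\begin{enumerate}[\rm(i)]
\item $(1-\veps)g\le \Phi^*b\le(1+\veps)g$ on $E$;
\item $|\partial E|_g\le C(\m/\veps^2)^{\frac{n-1}{n-2}}$ and $\vol_b(\Hb^n\setminus\Phi(E))\le C(\m/\veps^2)^{\frac{n}{n-2}}$;
\item $\displaystyle\int_E\big(|\Phi^*b-g|^2+|\nabla d\Phi|^2+R_g+n(n-1)\big)\,d\mu_g\le C\m$.
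\end{enumerate}
\end{thm}

\begin{coro}\label{main-coro}
Let $(M^n_j,g_j)$ be as in Theorem \ref{main}, with masses tending to zero. There are closed connected sets $E_j\subset M_j$ with bounded complements and $|\partial E_j|\to0$ such that, for any $p_j\in E_j$, the spaces $(E_j,p_j)$ with their length metrics and Riemannian measures converge to $\Hb^n$ in the pointed measured Gromov--Hausdorff sense.
\end{coro}

The constant in Theorem \ref{main} does not depend on the topology of $M$, on curvature bounds, or on the constants in the decay conditions. The power of $\m$ in the area bound cannot be improved. Indeed, in an AdS-Schwarzschild manifold of small mass $\m$, the hypersurface $\partial E$ must enclose a horizon of area comparable to $\m^{\frac{n-1}{n-2}}$. We do not claim that the power of $\veps$ is optimal. Maximal initial data $(g,k)$ obeying the dominant energy condition satisfy $R_g+n(n-1)\ge|k|^2$, so for them (iii) also bounds $\int_E|k|^2$.

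In \cite{CP} the estimates come from a mass formula for graphs. On a general non-spin manifold we have no such formula. Instead we apply the positive mass theorem to deformations of $g$ that gain scalar curvature, an idea used by Wang and Zhang \cite{WZ} with minimal graphs. Two difficulties are particular to the hyperbolic case.

First, the mass weighs scalar curvature by a solution of $\Delta N=nN$. This weight enters every deformation, and $\nabla\log N$ has no a priori bound. We stretch the metric across the level sets of $N$ so that $|\nabla\log N|\le\sqrt n$. At this particular threshold the stretching costs almost no scalar curvature, up to a divergence. We then apply $n+1$ bounded deformations, which give $L^2$ Hessian estimates for $N$ and for $n$ further functions.

Second, the Hessian estimates must be turned into a bound on the metric that is uniform up to infinity. The natural Hardy inequality fails for $n\le4$, and we supplement it with a term of Korn type.

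Some ingredients come from other work. Deformations with fixed lapse, and the linear conformal equation in Proposition \ref{weighted-pmt}, appear in dimension three in the preprint \cite{OAI}. The volume in that proposition is a static analogue of the volume-renormalized mass \cite{DKM}. Lemma \ref{stretch} is modeled on the Schoen--Yau identity for Jang graphs \cite{SY}, and the excision in Section \ref{sec-conv} follows the plan of \cite{DS}.

Section \ref{sec-mass} contains the definitions and a weighted form of the positive mass theorem. The two deformations are computed in Section \ref{sec-def}, and the equations they require are solved in Section \ref{sec-pot}. Section \ref{sec-est} contains the integral estimates. Theorem \ref{main} and Corollary \ref{main-coro} are proved in Section \ref{sec-conv}.

\section{The mass of asymptotically hyperbolic manifolds}\label{sec-mass}

We identify $\Hb^n$ with $\R^n$, with coordinates $x^i$, $r=|x|$, and
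\[
b=\frac{dr^2}{1+r^2}+r^2g_{\mathbb S^{n-1}},\qquad b^{ij}=\delta^{ij}+x^ix^j,\qquad V=\sqrt{1+r^2}.
\]
The functions $V,x^1,\dots,x^n$ satisfy $\nabla^2f=fb$. We write $O_k(r^{-s})$ for a tensor whose $b$-norm is $O(r^{-s})$, together with its first $k$ covariant derivatives. We put $\cR_g=R_g+n(n-1)$. Mean curvature is the divergence of the chosen unit normal.

\begin{definition}
A smooth, connected, complete manifold $(M^n,g)$ with compact, possibly empty, boundary is \emph{asymptotically hyperbolic} if the complement of a compact set is identified with the complement of a ball in $\Hb^n$ so that $e=g-b=O_2(r^{-s})$ for some $s>n/2$, and $r\cR_g$ is integrable. In such a chart, set
\begin{gather*}
\cH(g)=\lim_{R\to\infty}\int_{\{r=R\}}\mathbb U(\nu)\,d\mu_b,\\
\mathbb U=V(\dv_be-d\tr_be)+(\tr_be)\,dV-e(\nabla V,\cdot).
\end{gather*}
The \emph{mass} is the infimum of $\cH(g)/(2(n-1)|\mathbb S^{n-1}|)$ over all compositions of the chart with isometries of $\Hb^n$. The boundary is \emph{outer-minimizing} if no hypersurface enclosing it has smaller area.
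\end{definition}

We decrease $s$ so that $s\le \frac n2+\frac14$. Then $1<s\le n-\frac54$. Recall from \cite{CH} that
\begin{equation}\label{divU}
\dv_b\mathbb U=V\cR_g+O(r^{1-2s}).
\end{equation}
We use the positive mass theorem in the following form, which is contained in the case $k=g$ of \cite[Theorem 1.1]{HKLZ}.

\begin{thm}[\cite{HKLZ}]\label{pmt}
Let $(M^n,g)$, $n\ge3$, be asymptotically hyperbolic without boundary. Suppose that $g-b=O_k(r^{-s})$ and $\cR_g=O_k(r^{-2s})$ for all $k$. If $\cR_g\ge0$, then $\cH(g)\ge0$.
\end{thm}

Until Section \ref{sec-conv}, $M$ has no boundary. A \emph{weighted metric} is a pair $(\gamma,\phi)$ consisting of a metric and a positive function. We set
\[
\dv_\phi X=\phi^{-1}\dv_\gamma(\phi X),\qquad \Delta_\phi=\dv_\phi\nabla,\qquad \sS(\gamma,\phi)=R_\gamma-2\frac{\Delta_\gamma\phi}{\phi}.
\]
Thus $\sS$ is the scalar curvature of $\phi^2d\sigma^2+\gamma$ on $\R\times M$. For $(b,V)$ this is the model of $\Hb^{n+1}$ used in \cite{CP}.

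\begin{definition}
Let $\lambda>0$. A weighted metric on $M$ is \emph{$\lambda$-standard} if outside a compact set it is isometric to the exterior of a compact set in $(\Hb^n,\lambda^{-1}b,cV)$, for some constant $c>0$. Its \emph{excess volume} $\cV$ is the integral of $\phi\,d\mu_\gamma$ over the region inside a large hypersurface, minus the corresponding integral in the model.
\end{definition}

Let
\[
D(U)=\frac{(n-1)U^{\frac{2(n+1)}{n-1}}+2}{n+1}-U^2,\qquad U\ge0.
\]
Then $D(U)\ge c(n)(U-1)^2$. Young's inequality, used separately for $U\le2$ and $U\ge2$, gives
\begin{equation}\label{young}
|\varrho|\,|U^2-1|\le D(U)+C(n)\big(\varrho^2+|\varrho|^{\frac{n+1}2}\big),\qquad\varrho\in\R.
\end{equation}
The next statement assumes no sign for the curvature.

\begin{prop}\label{weighted-pmt}
If $(\gamma,\phi)$ is $\lambda$-standard, there is a smooth function $U>0$, tending to $1$ at infinity, such that
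\[
\int_M\Big(\tfrac{4n}{n-1}|\nabla U|^2+\big(\sS+\lambda n(n+1)\big)U^2+\lambda n(n+1)D(U)\Big)\phi\,d\mu_\gamma\le 2n\lambda\cV.
\]
\end{prop}

\begin{proof}
By scaling we may take $\lambda=c=1$. We first solve
\begin{equation}\label{yamabe}
-\tfrac{4n}{n-1}\Delta_\phi U+\sS U+n(n+1)U^{\frac{n+3}{n-1}}=0.
\end{equation}
Far out, $\sS=-n(n+1)$ and $\Delta_\phi r^{-m}=(m(m-n)+o(1))r^{-m}$. Hence, for $C\gg C'\gg1$, the functions $\max(0,1-C/r)$ and $\min(C',1+C/r)$, extended by constants, are a subsolution and a supersolution. The resulting solution is positive by the strong maximum principle. Near infinity $\Delta_\phi(U-1)=(n+1+o(1))(U-1)$. The barrier $r^{-n-1/2}$ and Schauder estimates give $U-1=O_k(r^{-n-1/2})$ for all $k$.

Put $\gamma'=U^{\frac4{n-1}}\gamma$ and $\phi'=U^{\frac2{n-1}}\phi$. This is a conformal change in dimension $n+1$, and \eqref{yamabe} says that $\sS(\gamma',\phi')=-n(n+1)$. The excess volume of the new pair exists as a limit, and equals
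\[
\cV'=\cV+\int_M\big(U^{\frac{2(n+1)}{n-1}}-1\big)\phi\,d\mu_\gamma.
\]
Multiplying \eqref{yamabe} by $U\phi$ and integrating shows that the left side of the asserted inequality equals $2n(\cV-\cV')$. It remains to prove $\cV'\ge0$.

We now drop the primes on $\gamma'$ and $\phi'$. We have $\Delta\phi-n\phi=O_k(r^{1/2-n})$, and the divergence theorem gives $\int(\Delta\phi-n\phi)=-n\cV'$. Solve
\[
\dv(\phi^2\nabla w)=\Delta\phi-n\phi,\qquad w=O_k(r^{-1-s}).
\]
This is done by exhaustion, with $r^{-1-s}$ as a barrier at infinity. The approximating solutions are uniformly bounded, since otherwise a normalized limit would be a nonzero decaying solution of the homogeneous equation.

As $\dv(\phi^2\nabla(\phi^{-1}+w))=-n\phi$, the minimum principle shows that $u=1+\phi w$ is positive. It satisfies $\Delta u/u=\Delta\phi/\phi-n/u$. For $\hat g=u^{\frac2{n-1}}\gamma$ we obtain
\[
u^{\frac2{n-1}}\cR_{\hat g}=\frac n{n-1}|\nabla\log u|^2+n\Big((n-1)u^{\frac2{n-1}}+\frac2u-(n+1)\Big).
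\]
The right side is non-negative by the arithmetic--geometric mean inequality, and it is $O_k(r^{-2s})$. Near infinity $\hat g=(1+f)b$, where $f-\frac2{n-1}(u-1)$ and its derivative are $o(r^{-n})$. For such a metric $\mathbb U=(n-1)(f\,dV-V\,df)$. Therefore
\[
\cH(\hat g)=-2\lim_{R\to\infty}\int_{\{r=R\}}\phi^2\partial_\nu w=2n\cV',
\]
and Theorem \ref{pmt} finishes the proof.
\end{proof}

\section{Deformations of weighted metrics}\label{sec-def}

In this section $\nu$ is the unit normal to the level sets of the function under consideration, pointing along its gradient. We write $\nabla^T$ and $\Delta_\Sigma$ for the gradient and Laplacian of those level sets.

\subsection{Boosting}
Given $(\gamma,\phi)$ and a vector field $v$ with $|v|<1$, define
\[
\gamma_v=\gamma+\frac{v^\flat\otimes v^\flat}{1-|v|^2},\qquad \phi_v=\phi\sqrt{1-|v|^2},\qquad h=\phi^{-1}\sym\nabla(\phi v^\flat).
\]
Then $\tr h=\dv_\phi v$, and
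\begin{equation}\label{boost-basic}
\phi_v\,d\mu_{\gamma_v}=\phi\,d\mu_\gamma,\qquad |dU|^2_{\gamma_v}\ge(1-|v|^2)|dU|^2_\gamma .
\end{equation}

\begin{lemma}\label{boost}
Let $G$ be smooth, with $G(p)=p$ for $p\le\frac32$ and $0<\theta:=pG'/G\le1$. Let $y$ be a smooth function, $p=\phi|\nabla y|$, and $v=tG(p)\nu$, where $t>0$ is a constant and $|v|^2\le\frac18$. Then, with $h^\circ$ the trace-free part of $h$,
\[
\sS(\gamma_v,\phi_v)\ge \sS(\gamma,\phi)+\tfrac12|h^\circ|^2\one_{\{p\le3/2\}}+\tfrac{n+1}{n}(\tr h)^2+2v(\tr h).
\]
\end{lemma}

\begin{proof}
Put $Y=\phi v$ and $\mathcal A=Y^\flat/\phi_v^2$. On $\R\times M$ consider the Lorentzian metric
\[
-\phi^2d\sigma^2+\gamma_{ij}(dx^i-Y^id\sigma)(dx^j-Y^jd\sigma)=-\phi_v^2(d\sigma+\mathcal A)^2+\gamma_v .
\]
Its slices $\{\sigma=\text{const}\}$ have unit normal $(\partial_\sigma+Y)/\phi$ and second fundamental form $h$. Compute its scalar curvature from the left side by the Gauss and Riccati equations, and from the right side by the Kaluza--Klein formula. This gives
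\[
\sS(\gamma,\phi)+|h|^2+(\tr h)^2+2v(\tr h)=\sS(\gamma_v,\phi_v)+\tfrac14\phi_v^2|d\mathcal A|^2_{\gamma_v},
\]
where $|d\mathcal A|^2=(d\mathcal A)_{ij}(d\mathcal A)^{ij}$. Now $\mathcal A=f(p)\,dy$ with $f=tG/(p(1-|v|^2))$. The last term therefore vanishes where $p=0$, and elsewhere equals
\[
\tfrac12|v|^2\Big(\theta-1+\frac{2\theta|v|^2}{1-|v|^2}\Big)^2|\nabla^T\log p|^2\le\tfrac12|v|^2|\nabla^T\log p|^2.
\]
Since $\nabla_\nu\nu=\nabla^T\log|\nabla y|$, we have $h(\nu,X)=\frac12|v|(1+\theta)X(\log p)$ for $X\perp\nu$. So the last term is at most $(1+\theta)^{-2}|h^\circ|^2$. As $\theta=1$ for $p\le\frac32$, the lemma follows.
\end{proof}

\begin{example}\label{models}
Let $(\gamma,\phi)=(b,V)$ and $0<t<1$. For $v=t\nabla\log V$ and $\lambda=1-t^2$,
\[
b_v=\frac{dr^2}{1+\lambda r^2}+r^2g_{\mathbb S^{n-1}},\qquad V_v=\sqrt{1+\lambda r^2}.
\]
This pair is isometric to $(\lambda^{-1}b,V)$.

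Next let $v=tV\nabla(x^i/V)$. Write $V=\varrho\cosh u$ and $x^i=\varrho\sinh u$, so that $b=\varrho^2du^2+b_{\Hb^{n-1}}$ and $Vv=t\partial_u$. With $\sinh\tilde u=\sinh u/\sqrt{1-t^2}$, we find
\[
b_v=\varrho^2d\tilde u^2+b_{\Hb^{n-1}},\qquad V_v=\sqrt{1-t^2}\,\varrho\cosh\tilde u .
\]
This pair is isometric to $(b,\sqrt{1-t^2}\,V)$.
\end{example}

\subsection{Stretching}
Let $0<\delta\le\frac1{20}$. Its value will be fixed in Section \ref{sec-est}, depending only on $n$. Fix a smooth non-increasing function $\chi$ that equals $1$ on $[0,\frac12]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. For $0\le G<\sqrt n$, set
\[
\ell=\sqrt n-G,\qquad\omega=\frac{\delta^2\chi(\ell/\delta)}{\ell},\qquad W=\sqrt{1+\omega},\qquad p=GW.
\]
The map $G\mapsto p$ is a diffeomorphism onto $[0,\infty)$. From now on $G$, $\omega$ and $W$ denote the resulting functions of $p$. We have $G(p)=p$ for $p\le\frac32$, and $0<\theta=pG'/G\le1$. For large $p$, $G$ is a smooth function of $p^{-2}$ with $G=\sqrt n-n\delta^2p^{-2}+O(p^{-4})$. Hence, for some $\theta_\infty>0$,
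\begin{equation}\label{theta}
\theta=\theta_\infty p^{-2}+O(p^{-4}),\qquad p\theta'=-2\theta_\infty p^{-2}+O(p^{-4}).
\end{equation}
Write $\dot\omega=G\,d\omega/dG$ and $H_0=n/G-G$. Where $\omega>0$ we have $\omega/\ell\le\dot\omega\le C\delta^2\ell^{-2}$ and $0<H_0\le3\ell$. Consequently, there and with $C=C(n)$,
\begin{equation}\label{omega}
\omega\le\delta\dot\omega,\quad \omega^2\le\delta^2\dot\omega,\quad \dot\omega H_0^2\le C\delta^2,\quad \dot\omega\le C\delta^{-2}W^4,\quad WH_0\le4\delta .
\end{equation}

For $0<\tau<\frac14$, let $F$ be a smooth non-decreasing function with $F(u)=0$ for $u\ge\log\tau$ and $F(u)=-4n$ for $u\le\log\tau-1$. Let $G_+$ be smooth and non-decreasing, equal to $\frac12$ near $p=0$ and to $G$ for $p\ge1$. For a function $u$ on $(M,g)$, with $p=|\nabla u|$, define
\[
\cQ[u]=\dv\Big(\frac{\nabla u}W\Big)+\frac{p^2}W-nW-G_+(p)F(u).
\]
This operator is smooth, elliptic and non-increasing in $u$, so it obeys the comparison principle. Let $H$ be the mean curvature of the level sets. Where $p\ge1$,
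\begin{equation}\label{Qlevel}
\cQ[u]/G=H+\theta\,\partial_\nu\log p-WH_0-F(u).
\end{equation}

\begin{lemma}\label{stretch}
Suppose that $\cQ[u]=0$. Set $N=e^u$ and $\bar g=g+\omega\,\nu^\flat\otimes\nu^\flat$. Then, with respect to $\bar g$,
\[
|\nabla\log N|=G(p)<\sqrt n,\qquad \Delta N=(n+\xi)N,\qquad|\xi|\le C\one_{\{N\le\tau\}} .
\]
Moreover, there is a smooth vector field $q$, vanishing where $\omega=0$, such that
\[
R_{\bar g}\ge R_g+2|q|^2-2\dv_Nq-C\delta^2\one_{\{\omega>0\}}-C\delta^{-2}\one_{\{N\le\tau\}} .
\]
Here $C=C(n)$.
\end{lemma}

\begin{proof}
We have $d\mu_{\bar g}=Wd\mu_g$ and $\nabla^{\bar g}N=W^{-2}\nabla^gN$. This gives the first assertions, with $\xi=G_+F/W$. Where $\omega=0$ it vanishes to infinite order, so it suffices to work in $\{\omega>0\}$.

Put $\bar\nu=\nu/W$, $\bar H=H/W$, and $j=\partial_{\bar\nu}\log G$, so that $\partial_{\bar\nu}\omega=\dot\omega j$. By \eqref{Qlevel},
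\[
T:=\bar H-F/W=H_0-j.
\]
A foliation with lapse $\psi$ and second fundamental form $A$ satisfies
\[
R=R_\Sigma-2\psi^{-1}\Delta_\Sigma\psi-2\partial_\nu H-H^2-|A|^2 .
\]
The level sets of $u$ have lapse $1/p$ in $g$ and $1/G$ in $\bar g$. Subtracting the two formulas and dropping $\omega|\bar A|^2\ge0$, we get $R_{\bar g}-R_g\ge I_1+I_2$, where
\[
I_1=2p\,\Delta_\Sigma(p^{-1})-2G\,\Delta_\Sigma(G^{-1}),\qquad I_2=\omega(2\partial_{\bar\nu}\bar H+\bar H^2)+\dot\omega j\bar H .
\]

Let $q_1=\nabla^T\log W$. Since $N$ is constant on the level sets, $\dv_Nq_1=\dv_\Sigma q_1-\la q_1,\nabla^T\log G\ra$. Since $W$ increases with $G$,
\[
I_1=2|q_1|^2-2\dv_Nq_1+2\la q_1,\nabla^T\log G\ra\ge2|q_1|^2-2\dv_Nq_1 .
\]

Let $q_2=-\omega T\bar\nu$. Using $\dv_N(f\bar\nu)=\partial_{\bar\nu}f+f(\bar H+G)$ and $\partial_{\bar\nu}F\ge0$, we find
\begin{align*}
I_2+2\dv_Nq_2&=2\omega\,\partial_{\bar\nu}\Big(\frac FW\Big)+\dot\omega j\Big(\frac FW-T\Big)+\omega\Big(\frac{F^2}{W^2}-T^2\Big)-2\omega GT\\
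&\ge\dot\omega(T-H_0)(T-F/W^3)-\omega T^2-2\omega GT .
\end{align*}
The first term in the last line is at least $\frac12\dot\omega T^2-2\dot\omega(H_0^2+F^2W^{-6})$. Also $2\omega G|T|\le\frac14\dot\omega T^2+4n\omega^2/\dot\omega$, and $\omega+2\omega^2\le\frac14\dot\omega$. By \eqref{omega},
\[
I_2+2\dv_Nq_2\ge2|q_2|^2-C\delta^2-C\delta^{-2}F^2 .
\]
Take $q=q_1+q_2$, and note that $q_1\perp q_2$.
\end{proof}

\section{Approximate static potentials}\label{sec-pot}

We now construct substitutes for $V$ and $x^i/V$ on an asymptotically hyperbolic manifold $(M,g)$. We extend $\log V$ and $x^i/V$ smoothly to $M$. In this section only, constants may depend on $(M,g)$. Both constructions use the following gradient estimate.

\begin{lemma}\label{gradient}
Let $\varrho>0$, $u_0$ and $u$ be smooth functions on a compact manifold $\Omega$ with boundary. Put $p=\varrho|\nabla u|$ and $\psi=\varrho(u-u_0)$. Suppose that, where $p\ge2$,
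\begin{equation}\label{geneq}
H+\theta(p)\,\partial_\nu\log p+\partial_\nu\log\varrho=B(x,u,p),\qquad\partial_uB\ge0 .
\end{equation}
Suppose that $\mathrm{Ric}$, $\psi$, $B$, $\partial_xB$ and $p^2\partial_pB$ are bounded by $\Lambda$, and that so are $\nabla\log\varrho$, $\varrho\nabla u_0$ and their first derivatives. Then
\[
\sup_\Omega p\le C(n,\delta,\Lambda)\big(1+\sup_{\partial\Omega}p\big).
\]
\end{lemma}

\begin{proof}
Let $f=\log p$ and $L\ge1$. Suppose that $f+L\psi$ has an interior maximum at a point where $p\ge2L$. We have $\nabla\psi=p\nu+Z$, where $Z=\psi\nabla\log\varrho-\varrho\nabla u_0$ is $O(1)$ and $\nabla Z=O(p)$. At the maximum it follows that
\[
\partial_\nu f=-Lp+O(L),\qquad\nabla_\nu\nu=\nabla^T\log|\nabla u|=O(L).
\]
Then \eqref{theta} and \eqref{geneq} give $H=O(1)$, and hence $\Delta_\Sigma\psi=O(1)$. Also $\partial_\nu\partial_\nu\psi=p\,\partial_\nu f+O(p)$. The second derivative test gives
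\[
\Delta_\Sigma f\le CL,\qquad\partial_\nu\partial_\nu f\le L^2p^2+CL^2p .
\]
By the variation formula for mean curvature, $\partial_\nu H\le\Delta_\Sigma\log|\nabla u|+C\le CL$. Differentiating \eqref{geneq} along $\nu$ and using \eqref{theta}, we obtain
\[
-CL\le\theta\,\partial_\nu\partial_\nu f+p\theta'(\partial_\nu f)^2\le-\theta_\infty L^2+CL .
\]
This is impossible for $L$ large, and the lemma follows.
\end{proof}

\begin{prop}\label{existN}
The equation $\cQ[u]=0$ has a smooth solution on $M$ with $N=e^u=V+O_2(r^{1-s})$. In particular $\bar g=g$ outside a compact set. For fixed $\delta$,
\begin{equation}\label{floor}
\int_{\{N\le\tau\}}N\,d\mu_{\bar g}\to0\qquad\text{as }\tau\to0 .
\end{equation}
\end{prop}

\begin{proof}
Fix $r_1$ large. Below, $o(1)$ denotes a quantity that is small when $r_1$ is large.

\emph{Upper barrier.} On $\{r\ge r_1\}$ take $N_+=V+C_1r^{1-s}$, where $C_1\approx r_1^s/(s-1)$ is chosen so that $\partial_rN_+=0$ at $r_1$. Extend it by a constant and mollify near $r_1$. We have $(\Delta-n)V=O(r^{1-s})$ and $(\Delta-n)r^{1-s}\le-r^{1-s}$. Hence $\Delta N_+<nN_+$. Since $|\nabla\log N_+|<\frac32$, it follows that $\cQ[\log N_++c]<0$ for every constant $c\ge-1$.

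\emph{Lower barrier.} On $\{r\ge r_1\}$ take $u_-=\log V-m$, where $m=C_2|\log\tau|r^{-s}$. Where $\omega=0$ we have, for $C_2$ large,
\[
\cQ[u_-]\ge(s(n+1-s)-o(1))m-Cr^{-s}>0 .
\]
Where $\omega>0$ we use $p=(1+sm)(1+o(1))$, $\partial_\nu\log p\ge-s-o(1)$, and $H=n-1+o(1)$. By \eqref{Qlevel} and \eqref{omega},
\[
\cQ[u_-]/G\ge n-1-s-4\delta-o(1)>0 .
\]
Only $F\le0$ was used, so the same holds for $u_-+c$ with any constant $c$. We take $C_2$ so large that $u_-\le\log\tau-2$ at $r_1$.

\emph{Existence.} Let $M_R$ be the region inside a large sphere $\{r=R\}$. Shift both barriers by small constants so that they equal $\log V$ on $\partial M_R$, and call the upper one $u_+$. For $\sigma\in[0,1]$ consider
\[
\cQ[u]=(1-\sigma)\cQ[u_+]\ \text{ in }M_R,\qquad u=\log V\ \text{ on }\partial M_R .
\]
For $\sigma=0$ the function $u_+$ is a solution, and the linearization is always invertible. Every solution satisfies $u\le u_+$. It also satisfies $u>\log\tau-1$, because at a lower interior minimum we would have $\cQ[u]\ge n>0$. Hence $u$ lies above the lower barrier on $\{r\ge r_1\}$.

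The barriers bound $\nabla u$ on $\partial M_R$. Lemma \ref{gradient}, with $\varrho=1$ and $u_0=\log V$, then bounds it everywhere. The lemma applies because $WH_0$ and $p^2(WH_0)'$ are bounded. The equation is now uniformly elliptic, and the H\"older gradient estimates \cite[Chapter 13]{GT} and Schauder estimates complete the continuity method.

At $\sigma=1$ the bounds on unit balls are independent of $R$. Letting $R\to\infty$ gives a solution with $u-\log V=O(r^{-s})$. By interpolation $p\to1$ at infinity. Thus $\Delta N=nN$ far out, and Schauder estimates give the stated decay.

\emph{Proof of \eqref{floor}.} The quantity $nW-p^2/W=GWH_0$ is bounded, so $|\dv(\nabla u/W)|\le C(n)$. By the lower barrier, $\{u<0\}\subset M_{C|\log\tau|}$ with $C$ independent of $\tau$. Testing with $\min(u,0)$ shows that $\int_{\{u<0\}}p^2W^{-1}d\mu_g$ grows at most like a power of $|\log\tau|$. Since $W\le1+p^2/W$, so does the $\bar g$-volume of $\{u<0\}$. This implies \eqref{floor}.
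\end{proof}

\begin{prop}\label{existy}
On $(M,\bar g)$ there are smooth functions
\[
y_i=x^i/V+O_2(r^{-1-s}),\qquad 1\le i\le n,
\]
such that $e_i=N\nabla y_i$ satisfies $\dv_N\big(e_i/W(|e_i|)\big)=0$.
\end{prop}

\begin{proof}
Put $\beta=\nabla\log N$ and $p=N|\nabla y|$. Where $p>0$ the operator equals
\begin{equation}\label{yop}
G(p)\big(H+\theta\,\partial_\nu\log p+\la\beta,\nu\ra\big).
\end{equation}
Where $p\le\frac32$ it is the linear operator $N^{-1}\dv(N^2\nabla y)$. We solve on $M_R$ with boundary values $\sigma x^i/V$, $\sigma\in[0,1]$. The maximum principle gives $|y|\le1$.

For $r_2$ large, consider $y_+=\sigma x^i/V+\psi$ on $\{r\ge r_2\}$, where $\psi=3(r_2/r)^{1+s}$. We have
\begin{gather*}
\dv(N^2\nabla(x^i/V))=O(r^{1-s}),\\
\dv(N^2\nabla\psi)=-\big((1+s)(n-s)+o(1)\big)N^2\psi .
\end{gather*}
So $y_+$ is a strict supersolution of the linear operator. Equivalently, the bracket in \eqref{yop} is negative when $\theta$ is replaced by $1$. Since $\theta\le1$, the function $y_+$ is also a supersolution of the nonlinear operator, provided that $\partial_\nu p\ge0$ wherever $p\ge\frac32$.

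To check this, write $N\nabla y_+=Z-m\beta$ up to an error $o(m)$ in $C^1$, where $Z=\sigma N\nabla(x^i/V)$ and $m=(1+s)N\psi$. Up to errors $o(1)$,
\begin{gather*}
|Z|\le1=|\beta|,\qquad\la Z,\beta\ra=0,\qquad\nabla_XZ=-\la Z,X\ra\beta,\\
\nabla\beta=\bar g-\beta\otimes\beta,\qquad\nabla\log m=-s\beta .
\end{gather*}
If $p\ge\frac32$, then $m\ge1$, and these relations give $p^2\partial_\nu p=(s+o(1))m^3>0$.

In the same way $\sigma x^i/V-\psi$ is a subsolution. By comparison,
\[
|y-\sigma x^i/V|\le\psi-\psi(R)\qquad\text{on }\{r_2\le r\le R\}.
\]
Lemma \ref{gradient}, with $\varrho=N$ and $u_0=\sigma x^i/V$, bounds $p$ independently of $R$. Existence and decay now follow as in Proposition \ref{existN}.
\end{proof}

\section{Integral estimates}\label{sec-est}

Assume now that $\cR_g\ge0$ and that the mass is at most $\m$, where $\m>0$. Choose the chart so that $\cH(g)\le C\m$. From here on, $C$ depends only on $n$. In particular it is independent of $\delta$ and $\tau$. Norms, derivatives and integrals are taken with respect to $\bar g$ unless stated otherwise. Define
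\[
\beta=\nabla\log N,\qquad K_0=\frac{\nabla^2N}N-\bar g,\qquad K_i=\frac1N\sym\nabla(N^2dy_i),
\]
and let $|K|^2=\sum_{\mu=0}^n|K_\mu|^2$. On the open set
\[
\cL=\{N>\tau,\ |\beta|<\tfrac32,\ |e_i|<\tfrac32\text{ for all }i\}
\]
we have $\bar g=g$, $\dv_N\beta=n$ and $\dv_Ne_i=0$. All the $K_\mu$ are trace-free there. At infinity, $K=O(r^{-s})$.

\subsection{The Hessian estimate}

\begin{prop}\label{hessian}
For each $\delta$, if $\tau$ is small enough, there is a smooth function $U:M\to[0,1]$, equal to $1$ near infinity, such that
\[
\int_M\Big(|\nabla U|^2+(1-U)^2+U^2\big(\cR_g+|K|^2\one_\cL\big)\Big)N\le C\m+C\delta^2\int_{\{\omega>0\}}N .
\]
\end{prop}

\begin{proof}
For large $R$, use a cutoff function of $r/R$ to define $(\gamma,\phi,\tilde y_i)$ equal to $(\bar g,N,y_i)$ on $M_R$ and to $(b,V,x^i/V)$ outside $M_{2R}$. Let $A_R=M_{2R}\setminus M_R$. Until the last paragraph of the proof we use the metric $\gamma$, and $o(1)$ refers to $R\to\infty$ with $\delta$ and $\tau$ fixed.

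The pair $(\gamma,\phi)$ is $1$-standard. Put $\xi=\Delta\phi/\phi-n$, which agrees with the earlier $\xi$ on $M_R$. The divergence theorem gives
\begin{equation}\label{xiV}
\int_M\xi\phi=-n\cV .
\end{equation}
On $A_R$ both $\xi$ and $\cR_\gamma$ are $O(R^{-s})$, and $\int_{A_R}\phi=O(R^n)$. Since $s>n/2$, terms of order $R^{-2s}$ on $A_R$ contribute $o(1)$ to integrals against $\phi$. In particular, \eqref{divU} gives
\begin{equation}\label{annulus}
\int_{A_R}\cR_\gamma\,\phi=-\cH(g)+o(1).
\end{equation}
By Lemma \ref{stretch},
\begin{equation}\label{Rgamma}
\cR_\gamma\ge\cR_g\one_{M_R}+2|q|^2-2\dv_\phi q+\varrho,
\end{equation}
where $\varrho=\cR_\gamma\one_{A_R}-C\delta^2\one_{\{\omega>0\}}-C\delta^{-2}\one_{\{N\le\tau\}}$.

Let $t^2=1/(8n)$. We apply Lemma \ref{boost} to each of the following $n+1$ vector fields.
\begin{itemize}
\item $v=t\nabla\log\phi$. This is the case $y=-1/\phi$, with the identity in place of $G$. Here $\tr h=nt+\zeta$ with $\zeta=t\xi$. We set $\lambda=1-t^2$.
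\item $v=t\phi\nabla\tilde y_i/W(\phi|\nabla\tilde y_i|)$. Here $\zeta=\tr h$ is supported in $A_R$ and is $O(R^{-s})$. We set $\lambda=1$.
\end{itemize}
In each case $|v|^2\le\frac18$, and $h^\circ=tK_\mu$ on $\cL\cap M_R$ for the corresponding index $\mu$. By Example \ref{models}, $(\gamma_v,\phi_v)$ is $\lambda$-standard. Its excess volume is still $\cV$, by \eqref{boost-basic} applied both to $M$ and to the model.

Use the identity $v(\zeta)=\dv_\phi(\zeta v)-\zeta\tr h$ in Lemma \ref{boost}. In both cases the result is
\[
\sS(\gamma_v,\phi_v)+\lambda n(n+1)\ge\cR_\gamma-2\lambda\xi+\tfrac{t^2}2|K_\mu|^2\one_{\cL\cap M_R}+2\dv_\phi(\zeta v)-\zeta^2 .
\]
Insert this and \eqref{Rgamma} into Proposition \ref{weighted-pmt}, and call the function it provides $U_\mu$. By \eqref{boost-basic}, the gradient term there is at least $\frac72|\nabla U_\mu|^2$. Integrate the two divergences by parts, and use
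\begin{align*}
2|q|^2U_\mu^2+4U_\mu\la q,\nabla U_\mu\ra&\ge-2|\nabla U_\mu|^2,\\
-4U_\mu\zeta\la v,\nabla U_\mu\ra&\ge-|\nabla U_\mu|^2-\zeta^2U_\mu^2 .
\end{align*}
Together with \eqref{xiV} and $\lambda n(n+1)\ge2$, this yields
\begin{multline*}
\int\Big(\tfrac12|\nabla U_\mu|^2+2D(U_\mu)+U_\mu^2\big(\cR_g+\tfrac{t^2}2|K_\mu|^2\one_\cL\big)\one_{M_R}\Big)\phi\\
\le\int(2\zeta^2-\varrho)\phi+\int(2\zeta^2-\varrho+2\lambda\xi)(U_\mu^2-1)\phi .
\end{multline*}
Apply \eqref{young} to the last integral and absorb one copy of $D(U_\mu)$. By \eqref{annulus}, what remains on the right is at most
\[
\cH(g)+C\delta^2\int_{\{\omega>0\}}N+C(n,\delta)\int_{\{N\le\tau\}}N+o(1).
\]

By \eqref{floor}, we can choose $\tau$ so that the third term is at most $\m$. Then choose $R$ so large that the $o(1)$ term and $\int_{M\setminus M_R}(\cR_g+|K|^2)N$ are at most $\m$, and $\gamma$ is uniformly close to $\bar g$. Let $\chi_1$ be a smooth cutoff that vanishes on $[0,\frac12]$ and equals $1$ on $[\frac34,\infty)$. The function $U=\prod_\mu\chi_1(U_\mu)$ has the required properties.
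\end{proof}

\subsection{The metric estimate}

Put $z=1/N$ and $y=(y_1,\dots,y_n)$. The quantities
\[
a=|\beta|^2+z^2-1,\qquad c_i=\la\beta,e_i\ra-zy_i,\qquad Q_{ij}=\la e_i,e_j\ra+y_iy_j-\delta_{ij}
\]
vanish in the model. Let $d^2=a^2+|c|^2+|Q|^2$. Then $d=O(r^{-s})$.

The Gram matrix of the $n+1$ vectors $-\beta,e_1,\dots,e_n$ is singular, and it equals $I-(z,y)\otimes(z,y)+O(d)$. Consequently there is $d_0(n)>0$ such that $\{d\le d_0\}\subset\cL\cap\{N>\frac12\}$, and on this set
\begin{equation}\label{gram}
|y|^2=1-z^2+O(d)=|\beta|^2+O(d),\qquad|\la\beta,e_i\ra|\le z|\beta|+C\sqrt d .
\end{equation}

By the definition of $K$, we have $\nabla\beta=\bar g-\beta\otimes\beta+K_0$ and $\nabla_Xe_i=-\la e_i,X\ra\beta+K_i(X)$. Also $\nabla z=-z\beta$ and $\nabla y_i=ze_i$. Hence on $\cL$, up to errors bounded by $C|K|$,
\begin{equation}\label{system}
\nabla a=-2a\beta,\qquad\nabla c_i=-c_i\beta-ae_i,\qquad\nabla Q_{ij}=-c_ie_j-c_je_i .
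\end{equation}

\begin{lemma}\label{korn}
There are a constant $c_0(n)>0$ and a smooth vector field $X$ on $M$ such that $|X|\le C\min(d,1)^2$ and
\[
\dv_NX\ge c_0\min(d,1)^2-C|K|^2\one_\cL-C\one_{\{N\le\tau\}} .
\]
\end{lemma}

\begin{proof}
We choose four constants depending only on $n$, in the following order: $\Lambda$ large, $\alpha$ small, $L$ large, and $\epsilon$ small. In this proof $C$ is independent of them, while $C'$ may depend on them.

Put $S=\alpha a^2+|c|^2+|Q|^2$. Let $\Theta=\Theta(S)$ be smooth, concave and non-decreasing, equal to $S$ for $S\le\epsilon^2$ and constant for $S\ge2\epsilon^2$. Then
\[
0\le\Theta'\le1,\qquad S\Theta'\le\Theta,\qquad\Theta\ge\min(S,\epsilon^2).
\]
Let $\eta=\eta(N)$ be smooth, positive and non-decreasing, equal to $e^{-Lz^2}$ for $N\ge\frac12$ and constant for $N\le\frac14$.

\emph{The Hardy term.} Let $X_1=\eta\Theta\beta$. Where $\Theta'\neq0$ we have $d\le C'\epsilon$, so \eqref{gram} and \eqref{system} apply. They give
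\[
\la\beta,\nabla S\ra\ge-|\beta|^2(4\alpha a^2+2|c|^2)-C\alpha^{-1/2}\big(z|\beta|+\sqrt d\big)S-C\sqrt S\,|K| .
\]
There we also have $\dv_N(\eta\beta)=\eta(n+2Lz^2|\beta|^2)$ and $|\beta|^2\le1+d$. Choose $L$ so that $C\alpha^{-1/2}z|\beta|\le\frac18+Lz^2|\beta|^2$. For $\epsilon$ small we get
\[
\eta^{-1}\dv_NX_1\ge\big(n-\tfrac14+Lz^2|\beta|^2\big)\Theta-\min(1,|\beta|^2)(4\alpha a^2+2|c|^2)\Theta'-C\sqrt\Theta\,|K| .
\]
If $Lz^2\ge4$, the term $Lz^2|\beta|^2\Theta$ absorbs the middle term. Otherwise we use $4\alpha a^2+2|c|^2\le2S+2\alpha a^2$ and $n\ge3$. Where $\Theta'=0$ we simply have $\dv_NX_1\ge(n+\xi)\eta\Theta$. Thus, on all of $M$,
\begin{equation}\label{X1}
\eta^{-1}\dv_NX_1\ge\tfrac34\Theta-2\alpha a^2\one_{\{S\le2\epsilon^2,\ Lz^2\le4\}}-C\sqrt\Theta\,|K|\one_\cL-C\one_{\{N\le\tau\}} .
\end{equation}

\emph{The Korn term.} Let $\chi_0$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. Define
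\begin{gather*}
\mu=(1+|c|^2/\epsilon^2)^{-1/2},\qquad\kappa=\mu c,\\
\Xi=\chi_0\Big(\frac{Lz^2}2\Big)\,\chi_0\Big(\frac{\alpha a^2}{\epsilon^2}\Big)\,\chi_0\Big(\frac{|Q|^2}{\epsilon^2}\Big)\,\chi_0\Big(\frac{|c|^2}{\Lambda^2\epsilon^2}\Big),\\
X_2=-8\alpha\,\eta\,\Xi\,a\sum_i\kappa_ie_i .
\end{gather*}
On the support of $\Xi$ we have $d\le C'\epsilon$, and so $\dv_Ne_i=0$ there. We also have
\[
|\kappa|\le\min(|c|,\epsilon)\le\sqrt\Theta,\qquad\alpha a^2\le4\Theta,\qquad\alpha|a||\kappa|\le2\sqrt\alpha\,\Theta .
\]
We compute $\eta^{-1}\dv_NX_2$ using \eqref{system}. The terms involving $K$ are bounded by $C'\sqrt\Theta\,|K|$. The other terms are as follows.
\begin{itemize}
\item Differentiating $\eta$, $a$, or one of the first two factors of $\Xi$ gives $O(\sqrt\alpha\,\Theta)$, because $Lz^2\le8$.
\item Differentiating the third factor of $\Xi$ gives $O(\Lambda\sqrt\alpha\,\Theta)$, because $|c|\le2\Lambda\epsilon$.
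\item Differentiating the fourth factor gives $O(\sqrt\alpha\,\Theta)+O(\alpha a^2|\kappa|/(\Lambda\epsilon))$. The second of these is $O(\Theta/\Lambda)$.
\item Let $J=\partial\kappa/\partial c$, so that $|Jc|\le|\kappa|$. Differentiating $\kappa$ gives $O(\sqrt\alpha\,\Theta)$ plus the main term
\[
8\alpha\,\Xi\,a^2\tr\big(J(I-y\otimes y+Q)\big).
\]
\end{itemize}
The symmetric matrix $J$ has eigenvalues $\mu$, with multiplicity $n-1$, and $\mu^3$. By \eqref{gram}, the trace is at least $\mu(n-2-Cd)\ge\mu/2$. So the main term is non-negative. On $\{S\le2\epsilon^2,\ Lz^2\le4\}$ we have $\Xi=1$ and $\mu\ge\frac12$, so there it is at least $2\alpha a^2$. This cancels the corresponding term in \eqref{X1}.

For $\Lambda$ large and $\alpha$ small, $X=X_1+X_2$ therefore satisfies
\[
\eta^{-1}\dv_NX\ge\tfrac12\Theta-C'\sqrt\Theta\,|K|\one_\cL-C\one_{\{N\le\tau\}} .
\]
Finally, $|X|\le C\Theta$, the function $\eta$ is comparable to $1$, and $\Theta$ is comparable to $\min(d,1)^2$, with constants depending only on $n$.
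\end{proof}

\begin{prop}\label{metric}
For a suitable $\delta=\delta(n)$ and for $\tau$ small, the function $U$ of Proposition \ref{hessian} satisfies
\begin{equation}\label{final}
\int_M\Big(\min(d,1)^2+|\nabla U|^2+(1-U)^2+U^2\big(\cR_g+|K|^2\one_\cL\big)\Big)N\le C\m .
\end{equation}
\end{prop}

\begin{proof}
Integrate the inequality of Lemma \ref{korn} against $U^2N$. The flux of $NX$ through $\{r=R\}$ is $O(R^{n-2s})$, which tends to zero. By the Cauchy--Schwarz inequality,
\[
\int U^2\min(d,1)^2N\le C\int\big(|\nabla U|^2+U^2|K|^2\one_\cL+\one_{\{N\le\tau\}}\big)N .
\]
Now use $1\le2U^2+2(1-U)^2$, Proposition \ref{hessian} and \eqref{floor}. They show that the left side of \eqref{final} is at most $C\m+C\delta^2\int_{\{\omega>0\}}N$.

The set $\{\omega>0\}$ is bounded. On it $|\beta|\ge\frac32$, and hence $d\ge1$. Since $C$ is independent of $\delta$, the last term can be absorbed once $\delta$ is small in terms of $n$.
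\end{proof}

\section{Convergence in the measured Gromov--Hausdorff sense}\label{sec-conv}

Define $\Phi:M\to\R^n=\Hb^n$ by $\Phi^i=Ny_i$. By Propositions \ref{existN} and \ref{existy}, $\Phi$ is asymptotic in $C^1$ to the chart at infinity. Hence every point far enough out in $\Hb^n$ has exactly one preimage.

\begin{lemma}\label{almost}
After decreasing $d_0$, the map $\Phi$ is a local diffeomorphism on $\{d\le d_0\}$, and there
\[
|\Phi^*b-g|\le Cd,\qquad|\nabla d\Phi|\le C(d+|K|).
\]
\end{lemma}

\begin{proof}
We have $\nabla\Phi^i=e_i+\Phi^i\beta$. For $w\in\R^n$, the definitions of $a$, $c$ and $Q$ give
\[
\Big|\sum_iw_i\nabla\Phi^i\Big|^2=|w|^2+(w\cdot\Phi)^2+Q(w,w)+2(w\cdot\Phi)(w\cdot c)+a\,(w\cdot\Phi)^2 .
\]
The first two terms on the right equal $b^{ij}w_iw_j$. The others are bounded by $Cd\,b^{ij}w_iw_j$. This proves the first two assertions.

Next, $\nabla^2\Phi^i=K_i+\Phi^i(g+K_0)$, while $\nabla^2x^i=x^ib$ on $\Hb^n$. So the components of $\nabla d\Phi$ are
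\[
K_i+\Phi^i(K_0+g-\Phi^*b).
\]
The vectors $\partial_i$ and $\sum x^i\partial_i$ have $b$-length at most $1$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\partial M=\emptyset$]
Let $\rho=(d^2+(1-U)^2)^{1/2}$. This function tends to zero at infinity and is smooth where it is positive. Let $\veps'=\veps/C_1$, where $C_1(n)$ is so large that $\{\rho\le\veps'\}\subset\{d\le d_0,\ U\ge\frac12\}$, and that on this set (i) holds with $\veps/2$ in place of $\veps$. On this set $\bar g=g$ and $N>\frac12$. By \eqref{system}, we also have $|\nabla\rho|\le C(d+|K|+|\nabla U|)$ there. Hence \eqref{final} gives
\begin{equation}\label{rho}
\int_{\{\rho\le\veps'\}}\big(|\nabla\rho|^2+d^2+|K|^2+\cR_g\big)\,d\mu_g\le C\m .
\end{equation}

\emph{A level set of small area.} We use an isocapacitary argument. For $t\in(\veps'/2,\veps')$ let $\cG_t=\{\rho\le t\}$. Let $k_t(x)$ be the number of preimages of $x\in\Hb^n$ in $\cG_t$, and set
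\[
A(t)=|\partial\cG_t|,\qquad v(t)=\int_{\Hb^n}(k_t-1)\,d\mu_b .
\]
For regular $t$, the function $k_t-1$ is integer valued and compactly supported. It jumps only across $\Phi(\partial\cG_t)$, and its total variation is at most $CA(t)$. The Sobolev inequality for BV functions on $\Hb^n$ gives
\[
|v(t)|\le\int|k_t-1|^{\frac n{n-1}}\le CA(t)^{\frac n{n-1}} .
\]
The function $v$ is non-decreasing. By the area and coarea formulas, for almost every $t$,
\[
A(t)^2\le\int_{\{\rho=t\}}|\nabla\rho|^{-1}\int_{\{\rho=t\}}|\nabla\rho|\le Cv'(t)\int_{\{\rho=t\}}|\nabla\rho| .
\]
Suppose that $A(t)\ge A_0>0$ for all regular $t$. Divide by $A(t)^2$, take square roots, and integrate in $t$. The Cauchy--Schwarz inequality and \eqref{rho} give
\[
\veps^2\le C\m\int_{\R}\frac{dv}{\max\big(A_0,|v|^{\frac{n-1}n}\big)^2}\le C\m\,A_0^{-\frac{n-2}{n-1}} .
\]
Hence some regular value $t$ satisfies $A(t)\le A_*:=C(\m/\veps^2)^{\frac{n-1}{n-2}}$.

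\emph{Injectivity.} The compact set $\Phi(\partial\cG_t)$ has $(n-1)$-dimensional Hausdorff measure at most $CA_*$. Cover it by finitely many small balls with $\sum r_j^{n-1}\le CA_*$, and sum cutoff functions for these balls. A suitable superlevel set of the sum is a bounded open neighborhood of $\Phi(\partial\cG_t)$ with smooth boundary of area at most $CA_*$.

Let $\Omega$ be the unbounded component of the complement of this neighborhood, and let $E=\Phi^{-1}(\Omega)\cap\cG_t$. The map $\Phi:E\to\Omega$ is a proper local diffeomorphism, hence a covering. It has one sheet near infinity, so it is a diffeomorphism.

Property (i) holds by construction. Property (ii) follows from $|\partial\Omega|\le CA_*$ and the isoperimetric inequality. Property (iii) follows from Lemma \ref{almost} and \eqref{rho}.
\end{proof}

We record a refinement. \emph{If $Z\subset M$ is compact and $\cR_g\ge1$ on its unit neighborhood, then $E$ can be chosen disjoint from $Z$.} To see this, multiply $U$ by a $2$-Lipschitz cutoff that vanishes on $Z$ and equals $1$ outside that neighborhood. Since $\bar g\ge g$, the term $U^2\cR_g$ shows that \eqref{final} remains valid, with a larger $C$.

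\begin{proof}[Proof of Theorem \ref{main} when $\partial M\ne\emptyset$]
We reduce to the previous case. If $w\ge0$ and $\Delta w\le nw$, then the convexity of $(1+w)^{\frac{n+2}{n-2}}$ shows that $g_w=(1+w)^{\frac4{n-2}}g$ satisfies
\begin{equation}\label{conf}
\cR_{g_w}\ge(1+w)^{-\frac4{n-2}}\cR_g .
\end{equation}
The inequality is strict where $\Delta w<nw$. The hypothesis on $w$ is preserved under composition with a concave non-decreasing function that vanishes at $0$.

Far out, $r^{-n}-r^{-n-1}$ satisfies $\Delta w<nw$. Composing it with such a function, we obtain $w_1>0$ on $M$ with $\Delta w_1<nw_1$, constant near $\partial M$. For small $\sigma>0$, the metric $g_{\sigma w_1}$ has $\cR>0$ and minimal boundary, and its mass is at most $2\m$. Double it across $\partial M$. By the deformation to a doubling metric in \cite{BH}, the double can be smoothed by a $C^0$-small change in an arbitrarily thin collar, keeping $\cR>0$.

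Next we close the second end. Let $w_2\ge0$ be supported in that end and equal to $r^{1/2}$ far out, where it satisfies $\Delta w_2\le nw_2$. Apply \eqref{conf} to a concave truncation of $\sigma'w_2$ that eventually equals a large constant $C_2$. For $\sigma'$ small, $\cR>0$ persists also on the compact set where $\Delta w_2>nw_2$.

Far out in the second end, the metric is now $(1+C_2)^{\frac4{n-2}}$ times a metric close to $b$. Cut along a large sphere and glue in a hyperbolic ball with the same scaling, interpolating over a collar of unit width before scaling. The unscaled curvature is bounded by $C(n)$. So for $C_2$ large, $\cR\ge1$ throughout the region where the conformal factor is constant.

We have obtained an asymptotically hyperbolic manifold without boundary, with $\cR\ge0$ and mass at most $2\m$. Apply the previous case with $\veps/2$. By the refinement, the resulting domain $E'$ can be chosen to avoid the glued ball and the interpolation collar. Then $\partial E'$ separates the two ends of the double.

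The outer-minimizing property, together with the submodularity of perimeter, shows that $\partial M$ has least area among the hypersurfaces separating the ends of the double of $(M,g)$. Along $\partial E'$ our metric is at least half of the doubled metric. Hence
\[
|\partial M|_g\le C|\partial E'|\le CA_* .
\]

Let $\Sigma\subset M$ be a hypersurface parallel to $\partial M$, just outside the smoothing collar, with $|\Sigma|\le2|\partial M|$. Repeat the injectivity step, removing a neighborhood of $\Phi(\partial E')\cup\Phi(\Sigma\cap E')$. The resulting domain $E$ is connected and misses $\Sigma$. It therefore lies in the part of $M$ where the metric is $g_{\sigma w_1}$. For $\sigma$ small, (i)--(iii) follow for $g$.
\end{proof}

The length metric of $\Phi(E)$ may still differ from the hyperbolic distance, for instance along thin corridors. One further excision removes this problem.

\begin{lemma}\label{network}
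Let $0<\eta<\frac1{100}$. There is $C_\eta=C(n,\eta)$ with the following property. Let $\Omega\subset\Hb^n$ be a closed connected smooth domain with bounded complement and $P=|\partial\Omega|\le1/C_\eta$. Then there is a closed connected set $\Omega'\subset\Omega$ with bounded complement such that
\[
|\partial\Omega'|+\vol(\Hb^n\setminus\Omega')\le C_\eta P .
\]
Moreover, $\Omega'$ is $\eta$-dense in $\Hb^n$, and its length metric is at most $(1+C\eta)\operatorname{dist}_b+C\eta$.
\end{lemma}

\begin{proof}
The linear isoperimetric inequality gives $\vol(\Hb^n\setminus\Omega)\le CP$. Consider the pairs of points at distance at most $1$ whose connecting segment is not contained in $\Omega$. By the Crofton formula, they form a set of measure at most $CP$.

Take a maximal $\eta^2$-separated set $\{p_j\}$ in $\Hb^n$, and choose points $q_j\in B(p_j,\eta^2)$ independently and uniformly at random. Let $\Gamma$ be the union of the segments $[q_j,q_k]$ with $\operatorname{dist}(p_j,p_k)\le\eta$. Let $Z$ be the set of points $x\in\Omega$ such that $[x,q_j]\not\subset\Omega$ for some $j$ with $\operatorname{dist}(x,p_j)\le\eta^2$. The balls have bounded overlap. So the expected number of segments of $\Gamma$ that leave $\Omega$, and the expected volume of $Z$, are both at most $C(n,\eta)P$. For $P$ small we can therefore choose the $q_j$ so that $\Gamma\subset\Omega$ and $\vol Z\le C(n,\eta)P$.

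Let $f$ be the distance to $\Gamma$ in the length metric of $\Omega$. Outside the bounded set $Z$ we have $f\le2\eta^2$. By the coarea formula there is $t\in(2\eta^2,3\eta^2)$ with $|\{f=t\}|\le\eta^{-2}\vol Z$. The set $\Omega'=\{f\le t\}$ satisfies the area and volume bounds. It is $\eta$-dense because it contains every $q_j$.

Each point of $\Omega'$ is joined to some $q_j$ by a path in $\Omega'$ of length at most $C\eta$. To join two of the $q_j$, follow the geodesic between them in steps of length $\eta/2$, and replace each intermediate point by a $q_k$ at distance at most $2\eta^2$. This produces a path in $\Gamma$ of the required length.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-coro}]
Let $\m_j\to0$ be positive upper bounds for the masses. Apply Theorem \ref{main} with $\veps_j=\m_j^{1/4}$. This gives embeddings $\Phi_j$ onto domains $\Omega_j$ with $|\partial\Omega_j|\to0$. Choose $\eta_j\to0$ so slowly that $C_{\eta_j}|\partial\Omega_j|\to0$, and let $E_j=\Phi_j^{-1}(\Omega_j')$, with $\Omega_j'$ as in Lemma \ref{network}. Then $|\partial E_j|\to0$.

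Given base points $p_j\in E_j$, compose $\Phi_j$ with an isometry of $\Hb^n$ so that $p_j$ is mapped to the origin. By (i) and Lemma \ref{network}, these maps have $\eta_j$-dense images, and their distortion tends to zero on balls of any fixed radius. They push the Riemannian measure of $E_j$ forward to a measure with density $1+O(\veps_j)$ on a set whose complement has volume tending to zero. This is pointed measured Gromov--Hausdorff convergence.
\end{proof}

\end{document}
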